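% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification\magstep1
\topmatter
\title
Heights, Ricci-flat metrics and the minimal models of Calabi-Yau manifolds
\endtitle
\endtopmatter
\def\Bir{\operatorname{Bir}}
\def\mult{\operatorname{mult}}
\def\div{\operatorname{div}}
\def\eps{\varepsilon}
\def\OO{\Cal O}

\document

Let $X$ be a Calabi-Yau manifold of dimension $n$, that is, a connected
complex projective manifold with a nowhere vanishing holomorphic $n$-form,
and let $\alpha\in N^1(X)_{\Bbb R}$ be ample. The ray through $\alpha$ has an
analytic invariant, the diameter $d(\alpha)$ of its Ricci-flat metric scaled
so that $\alpha^n=1$. It also has an algebraic invariant, the ratio
$\eps(\alpha)^n/\alpha^n$, where $\eps$ is the Seshadri constant. We prove that
if $X$ is defined over a number field, then
$$
d(\alpha)^2\le C\left(\frac{\alpha^n}{\eps(\alpha)^n}\right)^{2n+5},
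$$
with a single constant $C$ for all real ample classes on all smooth minimal
models of $X$. On average over the conjugates of $X$, the constant is linear in
a height of $X$ and otherwise depends only on $n$. In this form the inequality
holds for every $X$ (Theorem 3.3).

We deduce that simply connected Calabi-Yau threefolds of bounded height which
carry a real ample class with $\eps(\alpha)^3\ge c\,\alpha^3$ form a bounded
family (Theorem 4.2). In particular, a simply connected Calabi-Yau threefold has
finitely many minimal models if and only if, for some $c>0$, each of them
carries such a class (Theorem 4.4).

The motivation is the cone conjecture of Morrison [M] and Kawamata [K]. It
predicts that the nef and movable cones of $X$ are rational polyhedral up to
symmetry, and that $X$ has finitely many minimal models up to isomorphism.
Finiteness is known for models with an {\it integral\/} polarization of bounded
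degree [Sz, Se]. The difficulty is that a real class of volume one, far out in
the movable cone, has no evident reason to lie near such a polarization. The
hypothesis $\eps(\alpha)^3\ge c\,\alpha^3$ is invariant under scaling and does
not mention the lattice. The polarization of bounded degree is part of our
conclusion.

The first Calabi-Yau threefold with a non-polyhedral K\"ahler cone for which the
conjecture was verified is Schoen's fiber product, treated by Grassi and
Morrison [GM]. Its minimal models were counted by Namikawa [N], and [GLW]
extends the result of [GM] to higher dimensions. The conjecture is also known
for surfaces [To], abelian varieties [P] and, under an assumption on $b_2$,
hyperk\"ahler manifolds [AV]. F.~Xu [X] proves it for rationally connected
pairs, assuming good minimal models. Fibered Calabi-Yau threefolds are bounded
by [E]. These results depend on explicit geometry, a Torelli theorem or a
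fibration, and a general Calabi-Yau threefold offers none of the three.

On the metric side, Tosatti [T] bounds the diameter when $\alpha$ stays in a
bounded part of the K\"ahler cone of a fixed manifold. Classes of volume one do
not stay in such a part. For polarized abelian varieties, a bound for the
collapsing of the flat metric in terms of the Faltings height is Masser's matrix
lemma [Ma, Bo, Au]. Theorem 3.3 is an analogue for arbitrary Calabi-Yau
manifolds in which the degree of the polarization does not appear.

We do not prove the cone conjecture, nor the finiteness of minimal models
without hypothesis. For simply connected threefolds we reduce the second problem
to a lower bound for Seshadri constants, and that bound remains open. The
diameter inequality uses only published results. Its applications to finiteness
(3.6 and \S 4) also use recent preprints, chiefly [H] and [Li1, Li2].

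The idea is the following. Since $K_X$ is trivial, Wronskians of sections of
multiples of a line bundle $L$ are again sections of multiples of $L$. A lower
bound for the Seshadri constant lets us repeat this operation indefinitely, with
the order of differentiation proportional to the degree. We show that if the
diameter is large, each repetition makes the sections exponentially smaller. It
also preserves integrality, and nonzero integral sections cannot be arbitrarily
small. The estimate for Wronskians is a version in several variables of the
Pl\"ucker formulas for associated curves. The gain comes from counting the
sections that can concentrate on a ball, in the spirit of Colding and Minicozzi
[CM], by means of a theorem of Berman and Boucksom [BB].

\bigpagebreak

{\bf \S 1}

We first fix notation and recall some facts. Let $\Omega$ be a nonzero
holomorphic $n$-form on $X$. Put
$$
|\Omega|^2=(2\pi)^{-n}i^{n^2}\Omega\wedge\overline\Omega,\qquad
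\|\Omega\|^2=\int_X|\Omega|^2,\qquad \mu=|\Omega|^2/\|\Omega\|^2 .
$$
A {\it smooth minimal model\/} of $X$ is a Calabi-Yau manifold birational to $X$.
It is isomorphic to $X$ in codimension one.

For a divisor $D$ we regard $H^0(D)$ as the space of rational functions $f$ with
$\div f+D\ge0$. If $\Sigma,\Sigma'$ are finite sets of nonzero rational
functions, then $\Sigma\Sigma'$ denotes the set of products, and
$$
I(\Sigma)=\int_X\log\max_{f\in\Sigma}|f|\,d\mu .
$$
Thus $I(\Sigma\Sigma')=I(\Sigma)+I(\Sigma')$.

\definition{Definition 1.1}
For an ample real class $\beta$ on a projective manifold, let
$\eps(\beta)=\inf\beta\cdot\Gamma/\mult_x\Gamma$, taken over all curves
$\Gamma$ and all points $x\in\Gamma$. For $\alpha$ ample on $X$ put
$$
\delta(\alpha)=\sup\ \eps(\beta)^n/\alpha^n .
$$
The supremum is over all birational morphisms $\pi:Y\to X$ from projective
manifolds and all ample $\beta$ on $Y$ with $\pi^*\alpha-\beta$ pseudo-effective.
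\enddefinition

We have $\eps(\alpha)^n/\alpha^n\le\delta(\alpha)\le1$. We work with $\delta$,
which gives stronger statements than those announced above.

Let $r_j=\binom{n-1+j}{n-1}$ and $N_j=\binom{n+j}{n}$. These count the
multi-indices $I$ with $|I|=j$ and with $|I|\le j$. They satisfy
$$
nN_j=(j+n)r_j=(j+1)r_{j+1},\qquad \sum_{j\le k}jr_j=\frac{nkN_k}{n+1}.\tag1
$$

\definition{Definition-Proposition 1.2}
Let $N=N_k$. The {\it Wronskian\/} of order $k$ of rational functions
$f_1,\dots,f_N$ is
$$
W_k(f_1,\dots,f_N)=\det\left(\frac{\partial^If_j}{I!}\right)_{|I|\le k,\ j\le N}
\left(\frac{dz_1\wedge\dots\wedge dz_n}{\Omega}\right)^{kN/(n+1)} .
$$
It is independent of the local coordinates $z$. Let $Y$ be a projective manifold
birational to $X$, and put $K_Y=\div_Y\Omega$. If $D$ is a divisor on $Y$, the
Wronskians of elements of $H^0(D)$ lie in $H^0(ND+\frac{kN}{n+1}K_Y)$. They span
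a system without base points if $H^0(D)$ generates $k$-jets at every point.
\enddefinition

Indeed, the bundle of $k$-jets of $D$ has graded pieces
$\operatorname{Sym}^j\Omega^1_Y\otimes\OO_Y(D)$ for $j\le k$. By (1) its
determinant is $ND+\frac{kN}{n+1}K_Y$, and $W_k$ is the determinant of the
evaluation map.

Let $L$ be an ample divisor on $X$. A {\it weight\/} for $L$ is a function $\psi$
such that $\psi+\log|l|$ is continuous for every local equation $l$ of $L$. We
call $\psi$ psh if these functions are plurisubharmonic. In that case
$\theta_\psi=dd^c(\psi+\log|l|)$ is a positive current in the class of $L$, where
$dd^c=\frac i\pi\partial\bar\partial$. Every weight defines a norm on $H^0(mL)$
by
$$
\|f\|_\psi^2=\int_X|f|^2e^{-2m\psi}d\mu .
$$

\proclaim{Theorem 1.3 (Berman-Boucksom [BB, Theorem A])}
Let $\psi$ be a psh weight, let $g\ge0$ be a continuous function, and let $\phi$
be the largest psh weight with $\phi\le\psi-g$. Let $e^{2\Lambda_m}$ be the
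determinant of $\|\cdot\|^2_{\psi-g}$ with respect to $\|\cdot\|_\psi^2$ on
$H^0(mL)$. Then
$$
\lim_{m\to\infty}\frac{\Lambda_m}{m\,h^0(mL)}
=\frac1{(n+1)L^n}\sum_{j=0}^n\int(\psi-\phi)\,\theta_\phi^j\wedge\theta_\psi^{n-j}
\le\frac1{L^n}\int g\,\theta_\phi^n .
$$
\endproclaim

The last inequality holds because the terms of the sum increase with $j$, by
integration by parts, and because $\theta_\phi^n$ is carried by the set where
$\phi=\psi-g$.

\vskip 0.2in

{\bf \S 2 The analytic estimate.}

\bigpagebreak

In this section $X$ is a fixed complex manifold, and no arithmetic is involved.
We put $C_n=n^ne^{n+1}$.

\proclaim{Theorem 2.1}
Let $L$ be an ample divisor on $X$, and let $D$ be the diameter of the Ricci-flat
metric $\omega$ in the class of $L$. Let $s$ be a positive integer with
$\delta=s^n/L^n\le1$, and let $\Sigma\subset H^0(L)\setminus\{0\}$ be finite and
nonempty. For $m\ge1$ put $k=sm$ and $N=N_k$. Let $\Sigma_m$ be the set of nonzero
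Wronskians of order $k$ of elements of $\Sigma^m$, and put
$$
a_m=\frac{I(\Sigma_m)}{Nm}-I(\Sigma),\qquad
A=\frac s{2(n+1)}\log\frac{2C_n}{\delta\|\Omega\|^2},
$$
with $a_m=-\infty$ if $\Sigma_m$ is empty. Then:

(2.1.1) $a_m\le A+\frac1{2m}\log h^0(mL)$ for every $m$.

(2.1.2) $\limsup a_m\le A-c_n\delta^{2n+4}D^2$, where $c_n>0$ depends only on $n$.
\endproclaim

\demo{Proof}
We consider only those $m$ for which $\Sigma_m$ is nonempty. Choose a finite set
$G\subset H^0(rL)$ without base points, for some $r$. For $\eta>0$ put
$$
\psi=\log\max\Big(\max_{f\in\Sigma}|f|,\ \eta\max_{g\in G}|g|^{1/r}\Big).
$$
This is a psh weight, and $\int\psi\,d\mu\to I(\Sigma)$ as $\eta\to0$. It
therefore suffices to prove both statements with $\int\psi\,d\mu$ in place of
$I(\Sigma)$.

For any weight $\psi'$ let $p_j(\psi')=\sum|W_j|^2$, the sum being taken over
the $N_j$-element subsets of an orthonormal basis of
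$(H^0(mL),\|\cdot\|_{\psi'})$. It does not depend on the basis. The elements of
$\Sigma^m$ have $\|f\|_\psi\le1$, so the inequalities of Cauchy-Schwarz and
Hadamard give
$$
I(\Sigma_m)\le\frac12\int_X\log p_k(\psi)\,d\mu .
$$
Moreover $\int p_0(\psi')e^{-2m\psi'}d\mu=h^0(mL)$. Let $B\subset X$ have measure
$b>0$. Jensen's inequality and Lemma 2.2 below, applied to $mL$, give
$$
\frac1{2Nm}\int_B\log p_k(\psi')\,d\mu\le\int_B\psi'd\mu
+\frac b{2m}\log\frac{h^0(mL)}b
+\frac{bs}{2(n+1)}\log\frac{C_n}{b\delta\|\Omega\|^2}.\tag2
$$

(2.1.1) Take $B=X$ and $\psi'=\psi$ in (2).

(2.1.2) We first find a large ball on which $\theta_\psi^n$ has little mass. Put
$v=L^n$ and $\nu=\lceil4/\delta\rceil\le5/\delta$. Along a minimizing geodesic of
length $D$ we can center $\nu$ disjoint open balls of radius $R=D/(2\nu)$. One of
them has $\theta_\psi^n$-mass at most $\delta v/4$. Let $B$ be the concentric ball
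of radius $R/2$. Since $\mu$ is the normalized volume of a Ricci-flat metric, the
Bishop-Gromov inequality gives
$$
1>b=\mu(B)\ge(4\nu)^{-2n}\ge(\delta/20)^{2n}.
$$
Choose a smooth function $0\le\chi\le1$ which is supported in the larger ball,
equals $1$ on $B$, and satisfies $|\nabla\chi|\le3/R$. Put
$$
M=\frac{\delta^2R^2}{144\,n}\ge\frac{\delta^4D^2}{14400\,n}.
$$

Next we show that lowering the weight by $M$ on $B$ brings little mass into the
ball. Let $\phi$ be the largest psh weight below $\psi-M\chi$, and put
$u=\phi-\psi$. Then $-M\le u\le0$, and
$\theta_\phi^n-\theta_\psi^n=dd^cu\wedge T$ with
$T=\sum_{j<n}\theta_\phi^j\wedge\theta_\psi^{n-1-j}$. We have
$$
\int du\wedge d^cu\wedge T=\int(-u)(\theta_\phi^n-\theta_\psi^n)\le Mv,\qquad
\int d\chi\wedge d^c\chi\wedge T\le\frac9{R^2}\int\omega\wedge T=\frac{9nv}{R^2}.
$$
Integration by parts and the Cauchy-Schwarz inequality yield
$$
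\int\chi\,\theta_\phi^n\le\int\chi\,\theta_\psi^n+\frac3R\sqrt{nM}\,v
\le\frac{\delta v}2 .
$$
Apply 1.3 with $g=M\chi$. Since $h^0(mL)/N\to1/\delta$, we obtain
$$
\lim_{m\to\infty}\frac{\Lambda_m}{Nm}\le\frac M2 .\tag3
$$

Now choose a basis of $H^0(mL)$ which is orthonormal for $\psi$ and orthogonal for
$\psi-M\chi$. In the second norm its members have length at least $1$, and the
product of all these lengths is $e^{\Lambda_m}$. The product of any $N$ of them is
thus at most $e^{\Lambda_m}$, so
$$
p_k(\psi)\le e^{2\Lambda_m}\,p_k(\psi-M\chi).
$$
On $B$ we use this inequality, (3), and (2) with $\psi'=\psi-M\chi$. On
$X\setminus B$ we use (2) with $\psi'=\psi$. Since
$-b\log b-(1-b)\log(1-b)\le\log2$, the sum of the two estimates is
$$
\limsup\frac1{2Nm}\int_X\log p_k(\psi)\,d\mu\le\int_X\psi\,d\mu+A-\frac{bM}2 .
$$
The lower bounds for $b$ and $M$ do not depend on $\psi$, and they give (2.1.2).
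\qed
\enddemo

\proclaim{Lemma 2.2}
Let $L$ be ample, give $H^0(L)$ any Hermitian norm, and define $p_j$ as above.
Let $k\ge1$ and $N=N_k$, and suppose that $p_k\not\equiv0$. Then for every
$B\subset X$ of measure $b>0$,
$$
\int_B\log p_k\,d\mu\le N\int_B\log p_0\,d\mu
+\frac{bkN}{n+1}\log\frac{C_nL^n}{b\,k^n\|\Omega\|^2}.
$$
\endproclaim

\demo{Proof}
Let $U$ be the dense Zariski open set, outside the support of $L$, on which
$p_k>0$. Put $p_{-1}=1$ and $u_j=r_j^{-1}\log(p_j/p_{j-1})$. These functions are
integrable. Near a point of $U$ choose analytic coordinates with
$\Omega=dz_1\wedge\dots\wedge dz_n$. We claim that for $j<k$
$$
\det\big(\partial_a\bar\partial_{a'}\log p_j\big)\ge
\Big(\frac{N_j(j+n)}n\Big)^ne^{n(u_{j+1}-u_j)}.\tag4
$$

Let $F:U\to H^0(L)^*$ be the evaluation map, and put $F_I=\partial^IF/I!$. Let
$O_j$ be the span of the $F_I$ with $|I|\le j$, so that $p_j$ is their Gram
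determinant. Differentiation by $z_a$, followed by orthogonal projection, defines
a linear map $S_a:O_j\to O_j^\perp$. The formula for the Fubini-Study form of a
Grassmannian is
$$
\partial_a\bar\partial_{a'}\log p_j=\operatorname{tr}(S_{a'}^*S_a).
$$
A special unitary change of coordinates affects neither side of (4). We may
therefore assume that this matrix is diagonal at the given point.

Order the multi-indices by degree and then lexicographically. Let $g_I$ be the
distance of $F_I$ from the span of its predecessors. Then
$p_j/p_{j-1}=\prod_{|I|=j}g_I^2$. We have $\partial_aF_I=(I_a+1)F_{I+e_a}$, and
adding $e_a$ preserves the order. Hence, in the Gram-Schmidt bases, the entry of
$S_a$ in position $(I+e_a,I)$ is $(I_a+1)g_{I+e_a}/g_I$ for $|I|=j$. By (1), the
numbers $w_{a,I}=(I_a+1)/N_j$ with $|I|=j$ have sum $1$ for each $a$. The weighted
inequality of the means gives
$$
\operatorname{tr}(S_a^*S_a)\ge\sum_{|I|=j}(I_a+1)^2\frac{g_{I+e_a}^2}{g_I^2}
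\ge\prod_{|I|=j}\Big(N_j(I_a+1)\frac{g_{I+e_a}^2}{g_I^2}\Big)^{w_{a,I}}.
$$
The mean of $I_a+1$ is $(j+n)/n$, so convexity of $y\log y$ gives
$\prod_I(I_a+1)^{w_{a,I}}\ge(j+n)/n$. Now multiply over $a$. The exponent of
$g_I^{-2}$ for $|I|=j$ is $(j+n)/N_j=n/r_j$. The exponent of $g_I^2$ for
$|I|=j+1$ is $(j+1)/N_j=n/r_{j+1}$. This proves (4).

The function $p_j$ is a sum of squared moduli of sections of the ample divisor
$N_jL$. Hence $(\frac i{2\pi}\partial\bar\partial\log p_j)^n$ has integral at most
$N_j^nL^n$ over $U$, and (4) implies
$$
\int_Xe^{n(u_{j+1}-u_j)}d\mu\le\frac{n^nL^n}{(j+1)^n\|\Omega\|^2}.
$$
Apply Jensen's inequality on $B$, sum over consecutive indices, and use
$k^j/j!\le e^k$. For $j\le k$ we get
$$
\frac1b\int_B(u_j-u_0)\,d\mu\le\frac jn\log\frac{n^nL^n}{b\|\Omega\|^2}-\log j!
\le\frac jn\log\frac{n^nL^n}{b\,k^n\|\Omega\|^2}+k .
$$
Since $\log p_k=\sum_{j\le k}r_ju_j$ and $u_0=\log p_0$, the lemma follows from
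(1). \qed
\enddemo

\vskip 0.2in

{\bf \S 3 The arithmetic estimate.}

\bigpagebreak

Let $K\subset\Bbb C$ be a finitely generated field over which $X$ is defined,
together with divisors generating its N\'eron-Severi group. Let
$t=(t_1,\dots,t_p)$ be a transcendence basis of $K$. Let $S$ be the set of
embeddings $\sigma:K\to\Bbb C$ with $|\sigma(t_i)|=1$ for all $i$. We give $S$ the
probability measure obtained from Haar measure on the torus by weighting equally
the embeddings over each point. For a number field this is the uniform measure on
all embeddings.

Each $\sigma$ gives a conjugate $X^\sigma$, with measure $\mu_\sigma$ and with
ample classes $\alpha^\sigma$. For a finite set $\Sigma\subset K(X)^*$ we put
$J(\Sigma)=\int_SI(\Sigma^\sigma)\,d\sigma$.

\definition{Definition 3.1}
An {\it integral structure\/} on $X$ consists of $K$ and $t$ as above, a form
$\Omega$ defined over $K$, and a $\Bbb Z[t]$-subalgebra $\OO\subset K(X)$, subject
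to the following conditions.

(3.1.1) Every element of $K(X)^*$ has a nonzero $\Bbb Z[t]$-multiple in $\OO$.

(3.1.2) The Wronskians of elements of $\OO$, formed with $\Omega$, lie in $\OO$.

(3.1.3) The function $\log\|\Omega^\sigma\|$ is integrable on $S$, and
$\log|f^\sigma|$ is integrable for $d\mu_\sigma\,d\sigma$ whenever $f\in K(X)^*$.
For each divisor $D$ over $K$ there is a constant $C$ such that $J(f)\ge-Cm$ for
all $m\ge1$ and all nonzero $f\in\OO\cap H^0(mD)$.

The {\it height\/} of the structure is $h=-\int_S\log\|\Omega^\sigma\|\,d\sigma$.
We say that $X$ has {\it height at most\/} $H$ if it has an integral structure
with $h\le H$.
\enddefinition

A smooth minimal model $X'$ of $X$ is the Proj of the section ring of a divisor
defined over $K$. So it is defined over $K$, and it has the same function field,
divisors and spaces of sections as $X$. Thus {\it an integral structure on $X$ is
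also one on $X'$, of the same height.}

\proclaim{Proposition 3.2}

(3.2.1) Every Calabi-Yau manifold has an integral structure, over any field $K$ as
above.

(3.2.2) Suppose that $K$ is a number field and that $X$ has a flat projective model
$\Cal X$ over its integers with geometrically reduced fibers. Suppose that $\Omega$
generates the relative canonical sheaf on the smooth locus. Then $X$ has an
integral structure whose height is the Faltings height
$-[K:\Bbb Q]^{-1}\sum_\sigma\log\|\Omega^\sigma\|$ of $\Cal X$.
\endproclaim

\demo{Proof}
(3.2.1) Choose over $K$ a form $\Omega_0$ and a projectively normal embedding with
coordinates $x_0,\dots,x_r$. Let $H$ be the hyperplane section $x_0=0$. These data
spread out to a smooth family over a finite \'etale cover of the complement of a
hypersurface in $t$-space. We may assume that the fibers are connected, that none
lies in $x_0=0$, and that $\Omega_0$ vanishes on none. After translating $t$ by a
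suitable large integer vector, the hypersurface misses the unit torus. The
$X^\sigma$ then belong to a compact smooth family.

Put $K_0=\Bbb Q(t)$. Write $K(X)=K_0(z)(\vartheta)$, where $z=(z_1,\dots,z_n)$ and
$\vartheta$ has a monic minimal polynomial $F\in\Bbb Z[t,z][T]$. Let $\OO_0$ be the
localization of $\Bbb Z[t,z]$ at the polynomials in $z$ whose coefficients have no
common factor in $\Bbb Z[t]$. Put $\OO=\OO_0[\vartheta]$. Then (3.1.1) holds.

For (3.1.2) we use Eisenstein's argument. Choose a nonzero $a\in\Bbb Z[t]$ such
that $a/F_T(\vartheta)$ and $a\,dz_1\wedge\dots\wedge dz_n/\Omega_0$ lie in $\OO$.
We have
$$
F(z+a^2w,\vartheta+ay)=aF_T(\vartheta)\,y+a^2G(w,y),
$$
with $G$ in the ideal $(w,y^2)$ of $\OO[w,y]$. The equation
$y=-(a/F_T(\vartheta))\,G(w,y)$ has a solution in $\OO[[w]]$ without constant term.
So the Taylor expansion $z\mapsto z+a^2w$ maps $\vartheta$ into $\OO[[w]]$. It does
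the same for $\OO_0$, and hence for $\OO$. Thus $a^{2|I|}\partial^I/I!$ preserves
$\OO$. By (1), condition (3.1.2) holds for $\Omega=a^{-2(n+1)}\Omega_0$. The function
$\log\|\Omega^\sigma\|$ is integrable, because $\log\|\Omega_0^\sigma\|$ is bounded.

For $f\in H^0(mH)$ put $|f|_{FS}=|f|\,(|x_0|/\|x\|)^m$, and let $\|f\|_\sigma$ be
its maximum on $X^\sigma$. Green's formula gives, uniformly in our compact family,
$$
\int_{X^\sigma}\log|f|_{FS}\,d\mu_\sigma\ge\log\|f\|_\sigma-Cm .\tag5
$$
Take a finite set which spans $H^0(H)$ over $K_0$ and contains the $x_i/x_0$. Choose
a nonzero $Q\in\Bbb Z[t,z]$ which multiplies this set into $\Bbb Z[t,z,\vartheta]$.
Let $f\in\OO\cap H^0(mH)$ be nonzero. The coefficients of $Q^mf$ in the basis of
powers of $\vartheta$ lie in $K_0[z]\cap\OO_0$, which is $\Bbb Z[t,z]$ by Gauss's
lemma. So the norm of $Q^mf$ to $K_0(z)$ is a nonzero polynomial with integer
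coefficients. The mean of the logarithm of its modulus over the unit torus in
$(t,z)$ is therefore nonnegative.

The functions $Qx_i/x_0$ are integral over $\Bbb Z[t,z]$, hence bounded above this
torus. So the modulus of the norm at $(t,z)$ is at most
$C^m\prod_\sigma\|f\|_\sigma^{[K(X):K(z)]}$, where $\sigma$ runs over the embeddings
above $t$. It follows that
$$
\int_S\log\|f\|_\sigma\,d\sigma\ge-Cm .\tag6
$$
Since $|f|\ge|f|_{FS}$, (5) and (6) give $J(f)\ge-Cm$.

They also give integrability. Indeed, $\log\|f\|_\sigma$ has an integrable upper bound
in terms of the coefficients of $f$, and (5) for $f=1$ controls
$\log(\|x\|/|x_0|)$. Every element of $K(X)^*$ is a quotient of two such $f$.
Finally, for a general divisor $D$ choose $l$ and a nonzero
$g\in\OO\cap H^0(lH-D)$, and apply the bound to $fg^m$.

(3.2.2) Let $\OO$ consist of the functions which are regular at the generic points
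of all closed fibers. Then (3.1.1) is clear, and (3.1.2) follows by using \'etale
coordinates at these points. The model $\Cal X$ is normal. If $\Cal H$ is an
effective ample Cartier divisor on it, with generic fiber $H$, then
$\OO\cap H^0(mH)\subset H^0(\Cal X,m\Cal H)$. The section ring of $\Cal H$ is finitely
generated over $\Bbb Z$. So for some integer $a\ne0$, multiplication by $a^m$ takes
$\OO\cap H^0(mH)$ into the algebra constructed in (3.2.1). This gives (3.1.3) for
$H$, and then for every $D$ as before. \qed
\enddemo

\proclaim{Theorem 3.3}
Let $X$ be a Calabi-Yau manifold of dimension $n$ with an integral structure of
height $h$. For every ample class $\alpha\in N^1(X)_{\Bbb R}$,
$$
\int_Sd(\alpha^\sigma)^2\,d\sigma\le C(n)\,\max(1,h)\ \delta(\alpha)^{-(2n+5)},
$$
where $C(n)$ depends only on $n$.
\endproclaim

\demo{Proof}
Ricci-flat metrics vary continuously with the complex structure and the K\"ahler
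class. So the integrand is measurable in $\sigma$ and continuous in $\alpha$.

Choose $\pi:Y\to X$ and $\beta$ which nearly attain the supremum in 1.1. After
shrinking $\beta$ slightly, $\pi^*\alpha-\beta$ is big. Approximate $\alpha$ and
$\beta$ by rational classes and clear denominators. We obtain an ample divisor $L$ on
$X$ defined over $K$, an ample divisor $P\le\pi^*L$ on $Y$, and a positive multiple
$s$ of $n+1$ with $s<\eps(P)$. The ray of $L$ can be taken arbitrarily close to that
of $\alpha$, and $\delta=s^n/L^n\le1$ arbitrarily close to $\delta(\alpha)$. By
Fatou's lemma it is enough to prove the inequality for $L$, with $\delta$ in place of
$\delta(\alpha)$. We do not need $Y$ or $P$ to be defined over $K$.

For large $q$, the divisor $qP-K_Y$ is ample with Seshadri constant greater than
$sq+n$. Hence $H^0(qP)$ generates $sq$-jets at every point [La, \S 5.1]. Fix $q_0$
such that for $q\ge q_0$ this holds and the section ring of $qP$ is generated in
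degree one. Put $P'=P+\frac s{n+1}K_Y$. Since $K_Y=\div_Y\Omega$ is effective and
exceptional,
$$
H^0(qP)\subset H^0(qP')\subset H^0(qL)\qquad\text{for all }q\ge1.\tag7
$$

Call a finite set $\Sigma$ of nonzero elements of $\OO\cap H^0(qL)$ {\it full of
degree\/} $q$ if $q\ge q_0$ and its complex span contains $H^0(qP)$. Full sets exist
by (3.1.1). By (3.1.3) the number
$$
\tau=\inf\{J(\Sigma)/q:\ \Sigma\text{ is full of degree }q\}
$$
is finite. It depends on $L$ and $P$, but it will cancel.

Let $\Sigma$ be full of degree $q$. Form $\Sigma_m$ as in 2.1, with $qL$ and $qs$ in
place of $L$ and $s$, and put $q'=Nmq$. By (3.1.2) and 1.2,
$\Sigma_m\subset\OO\cap H^0(q'L)$. We claim that
$$
\tau\le J(\Sigma_m)/q'.\tag8
$$
The span of $\Sigma^m$ contains $H^0(mqP)$. Wronskians are multilinear, so by 1.2 the
span of $\Sigma_m$ contains a subspace $V\subset H^0(q'P')$ without base points. The
section ring of $q'P'$ is then a finite module over $\operatorname{Sym}V$. Thus there
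is an $i_0\ge1$ with
$$
H^0((i+i_0)q'P')=V^i\cdot H^0(i_0q'P')\qquad\text{for all }i\ge0 .
$$
Let $\Sigma_0\subset\OO$ be a basis of $H^0(i_0q'L)$. By (7), the set
$(\Sigma_m)^i\Sigma_0$ is full of degree $(i+i_0)q'$. Therefore
$(i+i_0)q'\tau\le iJ(\Sigma_m)+J(\Sigma_0)$, and (8) follows as $i\to\infty$.

Now apply 2.1 on each $X^\sigma$. Let $A_\sigma$ and $D_\sigma$ be the quantities
attached there to $L^\sigma$ and $s$. Passing to $qL$ and $qs$ leaves $\delta$
unchanged and multiplies both $A_\sigma$ and $D_\sigma^2$ by $q$. Inequality (8) says
that $q\tau\le J(\Sigma)+\int_Sa_m(\sigma)\,d\sigma$ for all $m$. By (2.1.1) the $a_m$
have a common integrable upper bound. Fatou's lemma and (2.1.2) give
$$
\tau\le\frac{J(\Sigma)}q+\int_S\big(A_\sigma-c_n\delta^{2n+4}D_\sigma^2\big)\,d\sigma .
$$
Taking the infimum over $\Sigma$, we see that the integral is nonnegative. In other
words,
$$
c_n\delta^{2n+4}\int_SD_\sigma^2\,d\sigma
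\le\frac s{n+1}\Big(h+\frac12\log\frac{2C_n}\delta\Big).
$$
Since $D_\sigma^2=(L^n)^{1/n}d(L^\sigma)^2$ and $s\le(L^n)^{1/n}$, the theorem follows.
\qed
\enddemo

\proclaim{Corollary 3.4}
Let $X$ be defined over a number field. There is a constant $C$ such that
$d(\alpha)^2\le C\,\delta(\alpha)^{-(2n+5)}$ for every ample real class $\alpha$ on every
smooth minimal model of $X$.
\endproclaim

\demo{Proof}
One integral structure serves for all the models, and the given embedding of $K$ has
measure $1/[K:\Bbb Q]$. \qed
\enddemo

\remark{Remark 3.5}
The height cannot be omitted from 3.3: elliptic curves have $\delta=1$ and unbounded
$d$. Nor can the ample cone be replaced by the whole K\"ahler cone when $h^{2,0}\ne0$.
On a simple abelian surface, a curve $\Gamma$ with a point of multiplicity $j$ has
$\Gamma^2\ge j(j-1)+2\ge j^2/2$. The Hodge index theorem then gives
$\eps(\alpha)^2\ge\alpha^2/2$ for every K\"ahler class, while the flat K\"ahler metrics of
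volume one have unbounded diameter.
\endremark

\medpagebreak

By [H, Theorem 1.8], compact K\"ahler manifolds of fixed dimension with Ricci curvature
bounded below, diameter bounded above and volume bounded away from zero fall into
finitely many deformation classes of complex manifolds. With 3.3 and 3.4 this gives:

\proclaim{Corollary 3.6}
Fix $n$, $H$ and $c>0$.

(3.6.1) There are finitely many deformation classes such that every Calabi-Yau $n$-fold
of height at most $H$, having an ample class with $\delta(\alpha)\ge c$, has a conjugate
in one of them.

(3.6.2) If $X$ is defined over a number field, its smooth minimal models having an ample
class with $\delta(\alpha)\ge c$ lie in finitely many deformation classes.
\endproclaim

\vskip 0.2in

{\bf \S 4 The threefold case.}

\bigpagebreak

From now on $X$ is a simply connected Calabi-Yau threefold. Its K\"ahler cone is its ample
cone. All its minimal models are smooth [Ko], and they are simply connected. A collection
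of such threefolds is {\it bounded\/} if its members carry very ample divisors of bounded
degree.

\proclaim{Proposition 4.1 (Wilson [Wi2], Li [Li1, Li2])}
The simply connected Calabi-Yau threefolds diffeomorphic to a given manifold form a bounded
collection.
\endproclaim

For $b_2=1$ the degree of the ample generator is a topological invariant. The case $b_2=2$
is [Wi2, Theorem 0.3]. For $b_2\ge3$, there are finitely many deformation types through
projective Calabi-Yau threefolds, by [Li1, Theorem 1.2] and [Li2, Corollary 1.2].

Each such type is bounded. Indeed, the K\"ahler cone of a very general deformation is
locally constant [Wi1]. Reflections in elliptic ruled surfaces preserve the cubic form and
carry any integral class in this cone to a nef class on the given member [Lu]. So all
members have a nef and big divisor of the same degree, and [Bi, Corollary 1.6] applies.

\proclaim{Theorem 4.2}
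Fix $H$ and $c>0$. The simply connected Calabi-Yau threefolds of height at most $H$ which
have a real ample class with $\delta(\alpha)\ge c$ form a bounded collection.
\endproclaim

\demo{Proof}
By (3.6.1), each such $X$ has a conjugate $X^\sigma$ in one of finitely many diffeomorphism
types. The fundamental group of $X^\sigma$ is virtually abelian, because $X^\sigma$ is
Ricci-flat. Its profinite completion is that of $\pi_1(X)$. Hence $X^\sigma$ is simply
connected, and by 4.1 it has a very ample divisor of bounded degree. Since $\sigma$ extends
to an automorphism of $\Bbb C$, so does $X$. \qed
\enddemo

\proclaim{Proposition 4.3 (Szendr\H oi [Sz]; see also [Se])}
A bounded collection contains only finitely many minimal models of $X$, up to isomorphism.
\endproclaim

From 4.2 and 4.3 we obtain:

\proclaim{Theorem 4.4}
Let $X$ be a simply connected Calabi-Yau threefold.

(4.4.1) For each $c>0$, the chambers of the movable cone which contain an ample class with
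$\delta(\alpha)\ge c$ form finitely many $\Bir(X)$-orbits.

(4.4.2) The threefold $X$ has finitely many minimal models up to isomorphism if and only if
there is a $c>0$ such that each minimal model without a fibration over a curve or a surface
has a K\"ahler class $\alpha$ with $\eps(\alpha)^3\ge c\,\alpha^3$.
\endproclaim

\demo{Proof}
(4.4.1) By 3.2, all minimal models of $X$ share an integral structure. By 4.2 and 4.3, only
finitely many of them have an ample class with $\delta(\alpha)\ge c$. Two chambers belonging to
isomorphic models differ by an element of $\Bir(X)$.

(4.4.2) The condition is clearly necessary. If it holds, the models without a fibration are
finite in number by (4.4.1). The others form a bounded collection [E, Corollary 1.2], and are
finite in number by 4.3. \qed
\enddemo

\Refs
\widestnumber\key{GLW}

\ref\key AV \by E. Amerik and M. Verbitsky
\paper Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds
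\jour Ann. Sci. \'Ec. Norm. Sup\'er. \vol 50 \yr 2017 \endref

\ref\key Au \by P. Autissier \paper Un lemme matriciel effectif
\jour Math. Z. \vol 273 \yr 2013 \endref

\ref\key BB \by R. Berman and S. Boucksom
\paper Growth of balls of holomorphic sections and energy at equilibrium
\jour Invent. Math. \vol 181 \yr 2010 \endref

\ref\key Bi \by C. Birkar \paper Geometry of polarised varieties
\jour Publ. Math. IH\'ES \vol 137 \yr 2023 \endref

\ref\key Bo \by J.-B. Bost
\paper P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres
\jour Ast\'erisque \vol 237 \yr 1996 \endref

\ref\key CM \by T. Colding and W. Minicozzi \paper Harmonic functions on manifolds
\jour Ann. of Math. \vol 146 \yr 1997 \endref

\ref\key E \by P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi
\paper Boundedness of some fibered K-trivial varieties
\paperinfo arXiv:2507.00973 \endref

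\ref\key GLW \by C. Gachet, H.-Y. Lin and L. Wang
\paper Nef cones of fiber products and an application to the cone conjecture
\jour Forum Math. Sigma \vol 12 \yr 2024 \endref

\ref\key GM \by A. Grassi and D. R. Morrison
\paper Automorphisms and the K\"ahler cone of certain Calabi-Yau manifolds
\jour Duke Math. J. \vol 71 \yr 1993 \endref

\ref\key H
\paper Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds
\paperinfo arXiv:2612.26793 \endref

\ref\key K \by Y. Kawamata \paper On the cone of divisors of Calabi-Yau fiber spaces
\jour Internat. J. Math. \vol 8 \yr 1997 \endref

\ref\key Ko \by J. Koll\'ar \paper Flops \jour Nagoya Math. J. \vol 113 \yr 1989 \endref

\ref\key La \by R. Lazarsfeld \book Positivity in algebraic geometry I
\publ Springer \yr 2004 \endref

\ref\key Li1 \by M.-L. Li
\paper Boundedness of Calabi-Yau threefolds I: Reducible cup cubic cases
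\paperinfo arXiv:2612.42527 \endref

\ref\key Li2 \by M.-L. Li
\paper Boundedness of Calabi-Yau threefolds II: Geometrically irreducible cup cubics
\paperinfo arXiv:2612.44207 \endref

\ref\key Lu \by W. Lutz \paper The Morrison cone conjecture under deformation
\paperinfo arXiv:2410.05949 \endref

\ref\key M \by D. R. Morrison
\paper Compactifications of moduli spaces inspired by mirror symmetry
\jour Ast\'erisque \vol 218 \yr 1993 \endref

\ref\key Ma \by D. Masser \paper Small values of heights on families of abelian varieties
\inbook Lecture Notes in Math. 1290 \publ Springer \yr 1987 \endref

\ref\key N \by Y. Namikawa \paper On the birational structure of certain Calabi-Yau threefolds
\jour J. Math. Kyoto Univ. \vol 31 \yr 1991 \endref

\ref\key P \by A. Prendergast-Smith \paper The cone conjecture for abelian varieties
\jour J. Math. Sci. Univ. Tokyo \vol 19 \yr 2012 \endref

\ref\key Se \by D. Serebrennikov \paper Constructibility aspects of the cone conjecture
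\paperinfo arXiv:2604.27303 \endref

\ref\key Sz \by B. Szendr\H oi \paper Some finiteness results for Calabi-Yau threefolds
\jour J. London Math. Soc. \vol 60 \yr 1999 \endref

\ref\key T \by V. Tosatti \paper Limits of Calabi-Yau metrics when the K\"ahler class degenerates
\jour J. Eur. Math. Soc. \vol 11 \yr 2009 \endref

\ref\key To \by B. Totaro \paper The cone conjecture for Calabi-Yau pairs in dimension 2
\jour Duke Math. J. \vol 154 \yr 2010 \endref

\ref\key Wi1 \by P. M. H. Wilson \paper The K\"ahler cone on Calabi-Yau threefolds
\jour Invent. Math. \vol 107 \yr 1992 \finalinfo Erratum, ibid. 114 (1993) \endref

\ref\key Wi2 \by P. M. H. Wilson \paper Boundedness questions for Calabi-Yau threefolds
\paperinfo arXiv:1706.01268 \endref

\ref\key X \by F. Xu \paper On the cone conjecture and boundedness of rationally connected pairs
\paperinfo arXiv:2612.18546 \endref

\endRefs

\enddocument
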